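# The number of survivors in planar competing first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Richardson model on $\mathbb Z^2$, let every site of a disk of radius $R$ start with a type of its own, and let all types spread at the same rate. We prove that the number of types that grow unboundedly is $R^{1/3+o(1)}$, as predicted by KPZ scaling. We also prove that the infinite geodesics from the origin have split into at most $t^{1/3+o(1)}$ branches by time $t$. This is the conjectured exponent in the highways and byways problem of Hammersley and Welsh. Finally, a type started at the tip of a cone of opening $\pi-2\varepsilon$ survives with probability at least $\varepsilon^{2+o(1)}$, whatever the direction of the cone. No assumption on the asymptotic shape is made. The proofs rest on a bound for the number of disjoint geodesics that covers all directions at once, including exceptional ones.

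## 1 Introduction

In the Richardson model on $\mathbb Z^2$, a healthy site becomes infected at a rate equal to its number of infected neighbors. In the version with competing types, introduced by Häggström and Pemantle [HP98], the site takes the type of the neighbor that infected it and keeps it forever. A type *survives* if it eventually occupies infinitely many sites. We consider types of equal strength. Two such types can both survive [HP98, GM05, H05], and so can four [H08]. In general, the question of how many can coexist amounts to counting infinite geodesics in first-passage percolation [A21].

Ahlberg, Deijfen and Sfragara [ADS26] studied a question of Benjamini in which one type starts at the tip of a cone and the other fills the rest of it. They proved that the tip never survives against a half-plane. They also proved that it can survive against any narrower cone, provided that the asymptotic shape has a tangent orthogonal to the axis of the cone. Survival thus requires the boundary of the initial set to bend, and it is natural to ask how much survival a given curvature allows.

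The basic example is a disk of radius $R$ in which every site has its own type. This is a standard model for the sectors seen in expanding microbial colonies [HHRN07, HN10], and Kardar–Parisi–Zhang (KPZ) scaling predicts about $R^{1/3}$ survivors. We prove this prediction.

### 1.1 Spatial growth and competition

Give the edges of $\mathbb Z^2$ independent weights $\omega_e$, exponentially distributed with mean one. Let $T(x,y)$ be the least total weight of a path from $x$ to $y$. The almost surely unique minimizer is the **geodesic** from $x$ to $y$. A **ray** is an infinite path whose finite segments are geodesics.

In the competition process, each site takes the type of the initial site closest to it in the metric $T$. By Kőnig's lemma, the type of an initial site $x$ survives if and only if it occupies a ray from $x$ [ADS26, Proposition 2].

**Theorem 1.** *Give every site $x$ with $|x|\le R$ its own type, and let $\mathcal N_R$ be the number of types that survive. For all $\varepsilon,q>0$ and all large $R$,*
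$$\mathbb P\big(R^{1/3-\varepsilon}\le \mathcal N_R\le R^{1/3+\varepsilon}\big)\ge 1-R^{-q}.$$

The rays from the origin form a tree $\mathcal T_0$. Hammersley and Welsh [HW65] called its edges highways and asked how many there are at a given distance. Let $Z_t$ be the number of edges $uu'$ of $\mathcal T_0$ with $T(0,u)\le t<T(0,u')$. This is the number of lineages at time $t$ that never die out, and it is conjectured to be of order $t^{1/3}$.

**Theorem 2.** *For every $\varepsilon>0$, almost surely, $Z_t\le t^{1/3+\varepsilon}$ for all large $t$. Moreover, at most $n^{4/3+\varepsilon}$ sites of $[-n,n]^2$ belong to $\mathcal T_0$ for all large $n$.*

Ahlberg, Hanson and Hoffman [AHH22] proved that the density of $\mathcal T_0$ tends to zero. Dembin, Elboim and Peled [DEP24] obtained polynomial estimates of this kind, with a small exponent, when the shape has enough extreme points.

For a unit vector $\xi$, let $\mathcal C_\alpha^\xi$ be the cone of points within angle $\alpha$ of $-\xi$. Let $G_{\xi,\alpha}$ be the event that a type started at the origin survives against a type occupying all other sites of this cone.

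**Theorem 3.** *For every $\xi$ and $\varepsilon>0$ we have $\mathbb P(G_{\xi,\alpha})\ge(\pi/2-\alpha)^{2+\varepsilon}$ for all $\alpha<\pi/2$ sufficiently close to $\pi/2$.*

We expect the exponents in Theorems 2 and 3 to be sharp, but we prove only the stated inequalities.

### 1.2 Competition and the asymptotic shape

The passage time $T(0,z)$ is approximated by a deterministic norm $\mu(z)$, whose unit ball is the **asymptotic shape**. Results on KPZ exponents usually assume that this shape has finite, nonzero curvature, which is not known. A recent manuscript [OAI26] asserts strict convexity and differentiability, and was used by Amir, Elboim and Kozma [AEK26] to rule out coexistence at unequal rates. We do not use it. Polynomial improvements of the classical variance bounds have been proved in rotationally invariant models [BSS26, AB26].

The curvature of the shape is not needed for Theorem 1, because the curvature comes from the disk. The times needed to reach a distant target from two sites at distance $r$ differ by a linear term and a random term of order $\sqrt r$. The disk penalizes a displacement $r$ along its boundary by $r^2/R$. The two effects balance at $r=R^{2/3}$, which suggests one survivor for each arc of that length.

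The main difficulty is the upper bound. A type may survive in an extremely thin sector, or along a single exceptional direction, and estimates for a fixed target do not detect such types. Theorem 15 below controls all rays simultaneously.

Several ingredients are borrowed. Counting disjoint geodesics with the van den Berg–Kesten inequality goes back to Basu, Hoffman and Sly [BHS22] in exactly solvable last-passage percolation; see also [Ha20]. The comparison of independent parallel strips appears in [C13], and path crossing in [AW99]. The change of measure in Lemma 7 is in the spirit of [WA90, C19, OAI26]. In place of exact formulas we use a coupling that shifts the territory of one type relative to the other.

Section 2 fixes notation, and Section 3 introduces the coupling. Section 4 derives the geometry of geodesics from an upper bound on increments, and Section 5 proves a matching lower bound. Section 6 bounds the number of disjoint rays, and Section 7 proves the three theorems.

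## 2 Passage times and tilts

Throughout, $N$ is a large parameter, $\delta>0$ is a small constant, and $K=\lceil N^\delta\rceil$. An event holds **with overwhelming probability** (w.o.p.) if it fails with probability $O(N^{-q})$ for every $q$. We write $X\prec Y$ if, for every $\varepsilon>0$, we have $X\le N^\varepsilon Y$ w.o.p.

Unless otherwise stated, sites and lengths are bounded by a fixed power of $N$. A statement that holds w.o.p. at one location therefore holds w.o.p. at all of them simultaneously. The passage times below have moments of every order bounded by powers of $N$, so exceptional events contribute negligibly to expectations.

Kesten [K93] proved that $\mathbb P(|T(0,z)-\mathbb ET(0,z)|\ge t|z|^{1/2})\le Ce^{-ct}$ for $t\le c|z|$. Alexander [Al97] proved that $0\le\mathbb ET(0,z)-\mu(z)\le C|z|^{1/2}\log(1+|z|)$. By a union bound, for every $\varepsilon>0$, w.o.p.,
$$|T(a,b)-\mu(b-a)|\le (N+|a|+|b|)^\varepsilon|b-a|^{1/2}\qquad\text{for all }a,b\in\mathbb Z^2,\tag{1}$$
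with no restriction on $|a|$ and $|b|$. Also w.o.p., all edge weights are at most $\log^2N$, and every self-avoiding path of $\lceil\log^2N\rceil$ edges has an edge of weight at least $1/10$.

A **tilt** is a number $\theta$ with $|\theta|<\mu(\mathbf e_2)$. All estimates are uniform for tilts in a compact interval. We call tilts in this interval **good**, and enlarge the interval finitely many times without comment. Put
$$\lambda(\theta)=\min_{u\in\mathbb R}\{\mu(1,u)-\theta u\},\qquad \rho_\theta(z)=\lambda(\theta)z_1+\theta z_2 .$$
Then $\lambda$ is positive and concave, and $\rho_\theta\le\mu$. Moreover, $\mu(z)-\rho_\theta(z)\ge c|z|$ whenever $z_1\le c|z|$.

Let $v(\theta)$ be the set of minimizing slopes $u$, which is nondecreasing in $\theta$. For an interval $J$ of tilts, let $\nu(J)$ be the length of the convex hull of $v(J)$. Since $-\lambda'\in v$, for $\theta<\theta'$ we have
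$$\rho_{\theta'}(z)-\rho_\theta(z)=(\theta'-\theta)(z_2-\bar vz_1)\quad\text{for some }\bar v\in[\max v(\theta),\min v(\theta')].\tag{2}$$

The **reduced weight** of a path from $a$ to $b$ is its weight minus $\rho_\theta(b-a)$. Let $H_n=\{z\in\mathbb Z^2:z_1=n\}$, and set
$$T^\theta(a,b)=T(a,b)-\rho_\theta(b-a),\qquad S_n^\theta(x)=\min_{z\in H_{x_1+n}}T^\theta(x,z).$$
By (1), we have $|S^\theta_n(x)|\prec\sqrt n$, and the optimal path stays within distance $Cn+N^\varepsilon$ of $x$ w.o.p.

## 3 Shifting one territory

Fix $\theta$, $n$ and $V\ge1$, and mark each site of $H_n$ independently with probability $1/V$. For $x\in H_0$, let $S(x)$ be the minimum of $T^\theta(x,z)$ over marked sites $z$, and let $\gamma_x$ be the optimal path. The case $V=1$ gives $S_n^\theta$. For $x,y\in H_0$ put $D=D_{x,y}=S(x)-S(y)$, which has mean zero.

Given $s\in\mathbb R$, start type 1 at $x$ at time $\theta x_2$, and start type 2 at $y$ at time $\theta y_2+s$. Let $\tau(u)$ be the time at which $u$ is infected. Ties occur only for a Lebesgue-null set of $s$, which we ignore. Then
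$$\min_{z\text{ marked}}\{\tau(z)-\rho_\theta(z)\}=\min\{S(x),S(y)+s\}=S(x)-(D-s)_+ .$$
We say that type 1 **wins** if $D<s$, and that type 2 wins otherwise. The **winning path**, $\gamma_x$ or $\gamma_y$, consists of sites of the winning type.

### 3.1 Contacts and junctions

A **contact** is a pair of neighbors $(u,v)$ such that $v$ is on the winning path, $u$ has the losing type, and $\tau(u)<\tau(v)$.

If $\gamma_x$ and $\gamma_y$ meet, they coincide from their first common site $v$, which we call the **junction**. An **entrance** is a pair $(u,v)$, where $v$ is the junction and $u$ precedes it on one of the two paths. There are at most two entrances. For a contact or an entrance, $v_+$ denotes the site after $v$ on the path, if there is one.

**Lemma 4.** *Let $\varphi\ge0$ be a function on $\mathbb R$, and let $\psi\ge0$ be a function of $u$, $v$, $v_+$ and $\omega_{vv_+}$. Then*
$$\int\varphi(s)\,\mathbb E\Big[\sum_{\text{contacts}}\psi\Big]\,ds=\mathbb E\Big[\varphi(D)\sum_{\text{entrances}}\psi\Big].$$

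*Proof.* We match the contacts for which type 1 wins with the entrances along $\gamma_y$; the other case is symmetric. Fix neighbors $u,v$, and condition on everything except $\omega_{uv}$. Let $T^\circ$ denote passage times avoiding this edge, and put
$$a(s)=\theta x_2+T^\circ(x,v)-\theta y_2-s-T^\circ(y,u).$$

Suppose that type 1 wins and $(u,v)$ is a contact. Then $a(s)=\tau(v)-\tau(u)$, so $0<a(s)<\omega_{uv}$. Lowering $\omega_{uv}$ to $a(s)$ changes no infection time. Afterwards $\gamma_x$ is still optimal, and type 2 does equally well by going to $u$, crossing to $v$ and following $\gamma_x$. In the new configuration, therefore, $(u,v)$ is an entrance along $\gamma_y$, and $D=s$.

Conversely, suppose that $(u,v)$ is an entrance along $\gamma_y$ when $\omega_{uv}=a$, and take $s=D$. Then $a=a(s)$. By uniqueness of optimal paths, type 2 reaches $u$ strictly first. Raising $\omega_{uv}$ by any amount makes type 1 win along the same path $\gamma_x$, with $(u,v)$ a contact.

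Neither operation changes $\psi$. Since $\mathbb P(\omega_{uv}>a)=e^{-a}$ is also the density of $\omega_{uv}$ at $a$, the change of variable from $s$ to $a(s)$ gives the identity for the pair $(u,v)$. Now sum over all pairs. ∎

### 3.2 The coupling

Let $\hat\omega$ assign independent exponential weights to the *oriented* edges, together with independent marks. Write $\hat S$ for the corresponding optimum. Fix a vector $e\in H_0$.

We generate $\omega$ from $\hat\omega$ in the order of infection. When a site $u$ is infected, put $u^*=u$ if it has type 1, and $u^*=u+e$ if it has type 2. For each healthy neighbor $u'$, read $\omega_{uu'}$ from the oriented edge $(u^*,u^*+u'-u)$. Read the mark of $u$ from $u^*$. If a requested variable has already been read, use a new independent one instead.

Each variable is selected before it is looked at, so $\omega$ has the correct law. Given everything that has been read, the unread weights of $\hat\omega$ are still independent exponentials.

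Take first $e=0$. An edge oriented from a later site to an earlier one cannot shorten an infection time, so the infection times in $\hat\omega$ equal $\tau$. Thus, for any two sources, the optimum has the same law in the oriented and unoriented models. For general $e$ it follows that
$$\mathbb E(D_{x,y+e}-s)_+-\mathbb E(D_{x,y}-s)_+=\mathbb E\big[\min\{S(x),S(y)+s\}-\min\{\hat S(x),\hat S(y+e)+s\}\big].\tag{3}$$
Both differences $D$ have mean zero. Hence, for convex $\phi$, integrating the left side of (3) against $\phi''(s)$ gives $\mathbb E\phi(D_{x,y+e})-\mathbb E\phi(D_{x,y})$.

To estimate the right side we copy the winning path into $\hat\omega$, shifting it by $e$ if type 2 wins. The copy has the same reduced weight, except possibly at sites $v$ with $v^*=u^*$ for an earlier site $u$. Such a site $u=v\pm e$ has the losing type.

**Proposition 5.** *For $x,y\in H_0$ we have $|S_n^\theta(x)-S_n^\theta(y)|\prec|x-y|^{1/2}$.*

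*Proof.* Take $V=1$, $x=0$, $y=r\mathbf e_2$ with $r\ge1$, and $e=-\mathbf e_2$. Let $M$ be the largest weight within distance 2 of $\gamma_x\cup\gamma_y$.

Each exceptional site $v$ of the winning path gives a contact $(u,v)$. The copy of the edge leaving $v$ then carries the weight of an edge at $u$, which is at most $M$. So the right side of (3) is at least minus the expectation of $M$ times the number of contacts.

There are no contacts unless $|s-D|\le M$, and $M\le\log^2N$ w.o.p. Put $a_k(r)=\mathbb ED^{2k}$. Taking $\phi(s)=s^{2k}$ and using Lemma 4 with $\psi=1$, we obtain
$$a_k(r)\le a_k(r-1)+C_k(\log N)^2a_{k-1}(r)+1,$$
where the last term covers the event $\{M>\log^2N\}$. By induction, $a_k(r)\le C_k(r\log^2N)^k$. Markov's inequality completes the proof. ∎

## 4 Geodesics and Busemann functions

### 4.1 Concentration

**Proposition 6.** *Let $J=[\theta-\Delta,\theta+\Delta]$ consist of good tilts, and put $W=n\nu(J)+\Delta^{-2}$. Then $|S_n^\theta(0)|\prec\sqrt W$. Moreover, for $v\in v(\theta)$, every site $u$ of the optimal path satisfies $|u_2-vu_1|\prec W$.*

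*Proof.* We may assume that $n\le N$ and $\Delta\ge1/N$. Suppose that $|S_n^\theta|\prec N^\alpha\sqrt W$ for all choices of $n$, $\theta$ and $\Delta$. This holds for $\alpha=1/2$ by (1). We show that it then holds for $\alpha/2$.

Apply the assumption to the tilts $\theta'\in\{\theta,\theta\pm\Delta/2\}$, with windows of half the size. It gives $-T^{\theta'}(a,b)\prec N^\alpha\sqrt W$ for all sites $a,b$ of the optimal path; when $b_1\le a_1$, use (1) instead. For a site $u$ of the path, subtracting the part of the path after $u$ shows that $T^\theta(0,u)\prec N^\alpha\sqrt W$. Comparing with $T^{\theta\pm\Delta/2}(0,u)$ by means of (2), we get
$$|u_2-vu_1|\prec \Delta^{-1}N^\alpha\sqrt W+W\prec N^\alpha W.\tag{4}$$

Thus w.o.p. $S_n^\theta(x)$ equals its version restricted to a strip of half-width $N^{\alpha+\varepsilon}W$. For two sources at distance $3N^{\alpha+\varepsilon}W$, the restricted versions are independent and identically distributed, and Proposition 5 bounds their difference. By symmetrization,
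$$|S_n^\theta-\mathbb ES_n^\theta|\prec N^{\alpha/2}\sqrt W.$$

This bound holds at all sources simultaneously, and $S_{2n}^\theta(0)=\min_{u\in H_n}\{T^\theta(0,u)+S_n^\theta(u)\}$. Therefore $|\mathbb ES^\theta_{2n}-2\mathbb ES^\theta_n|\le N^{\alpha/2+\varepsilon}\sqrt W$. Apply this with $(2^jn,2^jN)$ in place of $(n,N)$, which multiplies $W$ by at most $2^j$. Since $\mathbb ES_m^\theta/m\to0$,
$$|\mathbb ES_n^\theta|\le\sum_{j\ge0}2^{-j-1}(2^jN)^{\alpha/2+\varepsilon}(2^jW)^{1/2}\le CN^{\alpha/2+\varepsilon}\sqrt W .$$
So $\alpha$ can be taken arbitrarily small. The second assertion then follows from (4). ∎

**Lemma 7.** *Every interval $J$ of good tilts satisfies $\nu(J)\ge c|J|^{10}$.*

*Proof.* Otherwise there are arbitrarily small $\Delta$, and tilts $\theta$, with $\nu([\theta-\Delta,\theta+\Delta])\le\Delta^{10}$. Take $N=n=\lceil\Delta^{-10}\rceil$, so that $W\le3n^{1/5}$. By Proposition 6, w.o.p. $|S_n^\theta(0)|\le n^{1/8}$, and the optimal path lies in a deterministic set of at most $n^{5/4}$ edges.

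Multiply the weights of these edges by $1+n^{-2/3}$. This changes the law by $O(n^{5/8-2/3})$ in total variation. With probability tending to one, both configurations therefore have the two properties above. But the optimal path of the new configuration has weight at least $cn$, so it is lighter by $cn^{1/3}$ in the old configuration. This is a contradiction. ∎

A corner of the shape would give an interval with $\nu(J)=0$. So, by lattice symmetry, $\mu$ is continuously differentiable away from the origin.

For $z_1>0$ define the **tilt of $z$** by $\theta(z)=\partial_2\mu(z)$. The tilt of a path is that of its displacement. Since $\mu$ is not a multiple of the $\ell^1$ norm, the vectors with $|z_2|\le z_1$ have tilts in a compact interval $\Theta_1\subset(-\mu(\mathbf e_2),\mu(\mathbf e_2))$, which we include among the good tilts.

The quantity $\mu(1,u)-\rho_\theta(1,u)$ is the integral of $\theta(1,\cdot)-\theta$ from $v(\theta)$ to $u$. Lemma 7 therefore gives, for good $\theta$,
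$$\mu(z)-\rho_\theta(z)\ge c|z|\min\{1,|\theta(z)-\theta|\}^{11},\tag{5}$$
where the minimum is read as 1 if $z_1\le0$.

### 4.2 Direction and crossing

A path is **$\kappa$-optimal** if its weight exceeds the passage time between its endpoints by at most $\kappa$. Its subpaths are then $\kappa$-optimal too. The **span** of a path is the Euclidean distance between its endpoints.

**Lemma 8.** *The following holds w.o.p. for every $\kappa\le K^{3/2}$ and every $\kappa$-optimal path with good tilt, whose final site may be arbitrarily far away. Each subpath of span $\ell\ge(\kappa+1)K^{1/4}$ has tilt within $C(\ell^{-1/3}+\kappa/\ell)^{1/11}$ of the tilt of the path.*

*Proof.* Move the endpoints of the path inward, one step at a time. This produces a nested sequence of subpaths, ending with the given one, whose spans halve at each stage except the last. At the last stage the span decreases by at most a factor two.

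Consider a member of the sequence with span $L$ and tilt $\theta$. It has $\mu=\rho_\theta$ on its displacement. Apply (1) to the three pieces into which the next member divides it. Since $\mu-\rho_\theta\ge0$ on each piece, the displacement $z$ of the next member satisfies $\mu(z)-\rho_\theta(z)\le CL^{2/3}+\kappa$.

By (5), the tilt changes by at most $C(L^{-1/3}+\kappa/L)^{1/11}$ at this stage. These bounds form a geometric series. ∎

In particular, such subpaths advance to the right by at least $c\ell$. A geodesic with good tilt can thus pass to the left of its first site, or to the right of its last site, only within distance $o(K)$ of that site. We refer to these facts as **directedness**.

**Lemma 9.** *The following holds w.o.p. Consider geodesics with good tilts from $a$ to $b$ and from $a'$ to $b'$. Suppose that $|a_1-a_1'|\le2$, $|b_1-b_1'|\le2$, $a_2'-a_2\ge K/2$ and $b_2-b_2'\ge K/2$. Then they share a site.*

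*Proof.* Extend each geodesic by a horizontal half-line to the left of its first site, and another to the right of its last site. The extended curves have opposite orders at the two ends, so they intersect. By directedness, the half-lines of one curve do not meet the other curve. ∎

For a fixed $n\ge K$, write $t^\theta(x,j)=T^\theta((0,x),(n,j))$, and call $j-x$ the **displacement**. Put
$$S^\theta(x)=\min_jt^\theta(x,j),\qquad F^\theta(j)=\min_xt^\theta(x,j).$$
By rotation through $\pi$, Propositions 5 and 6 apply to $F^\theta$ as well. By (1) and (5), the minimizers have tilts within $Cn^{-1/33}$ of $\theta$. We say that a tilt $\vartheta$ **dominates** $d$ if all minimizers for $S^\vartheta$ and $F^\vartheta$ have displacement at least $d$.

**Lemma 10.** *The following holds w.o.p. Suppose that $\vartheta$ dominates $d$, that $(n,j-x)$ has good tilt, and that $0\le u\le d-(j-x)$. Then*
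$$t^\vartheta(x-u,j)-t^\vartheta(x,j)\le S^\vartheta(x-u)-S^\vartheta(x)+K^2,$$
$$t^\vartheta(x,j+u)-t^\vartheta(x,j)\le F^\vartheta(j+u)-F^\vartheta(j)+K^2 .$$
*Both right sides are at most $2K^2(1+u)^{1/2}$.*

*Proof.* Let $j'\ge j$ be optimal for $S^\vartheta(x-u)$. Then
$$t^\vartheta(x-u,j)+t^\vartheta(x,j')\le t^\vartheta(x-u,j')+t^\vartheta(x,j)+K^2 .$$
If $u$ and $j'-j$ are both at least $K$, this follows by exchanging the tails of the two geodesics on the right, which meet by Lemma 9. Otherwise it follows from the bound on edge weights.

Since $t^\vartheta(x,j')\ge S^\vartheta(x)$, the first inequality follows. The second is symmetric, and the last assertion is Proposition 5. ∎

There is a mirror version, for decreasing the displacement when all minimizers have displacement at most $d$.

### 4.3 Busemann functions

Let $|z_k|\to\infty$ and $\theta(z_k)\to\theta$. A pointwise limit $\beta$ of $T(\cdot,z_k)-T(0,z_k)$ is called a **Busemann function with tilt $\theta$**. Such limits exist along subsequences.

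From any site $x$, a subsequence of the geodesics to $z_k$ converges to a ray, along which $T(x,u)=\beta(x)-\beta(u)$. A ray has tilt $\theta$ if some sequence $z_k$ of its own sites has $\theta(z_k)\to\theta$. The same identity then holds along it for the resulting $\beta$. Every ray has a tilt in $\Theta_1$ after a lattice symmetry.

**Proposition 11.** *For every $\delta>0$, w.o.p., every Busemann function $\beta$ with good tilt $\theta$ satisfies, for all $x,y\in\mathbb Z^2$ without restriction,*
$$|\beta(x)-\beta(y)-\rho_\theta(y-x)|\le(N+|x|+|y|)^\delta(1+|x-y|)^{1/2}.$$

*Proof.* By a union bound over the scales $2^iN$, it suffices to treat $|x|,|y|\le CN$. As $\delta$ is arbitrary, we may lose a fixed power of $K$.

First let $y$ lie directly above $x$. Put $n=N^{40}$, and let $b$ be the first site of the ray from $y$ at horizontal distance $n$. Then
$$\beta(x)-\beta(y)\le T(x,b)-T(y,b).$$
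By Lemma 8, the tilt of $b-y$ is within $Cn^{-1/33}=o(1/N)$ of $\theta$. Choose $\vartheta\in N^{-2}\mathbb Z$ within $N^{-2}$ of $\theta+1/N$. By Lemma 7, the minimizers for $\vartheta$ have displacements exceeding that of $b-y$ by at least $cnN^{-10}$. So Lemma 10 applies, and gives
$$T(x,b)-T(y,b)\le\theta(y_2-x_2)+CK^2(1+|x-y|)^{1/2}.$$
The reverse bound follows from the mirror argument, using the ray from $x$.

Now let $x_1<y_1$. For $u$ on the vertical line through $y$ we have $\beta(x)\le T(x,u)+\beta(u)$. Equality holds at the first site where the ray from $x$ meets this line, and that site has $|u-x|\le C|x-y|+K$.

For the lower bound, take this site and use $T^\theta(x,u)\ge-N^\varepsilon|u-x|^{1/2}$, from (1). For the upper bound, take $u$ closest to the line through $x$ with a slope in $v(\theta)$, and use (1) again. In both cases the vertical estimate controls $\beta(u)-\beta(y)$. ∎

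**Lemma 12.** *Put $W=n\nu([\theta-2\Delta,\theta+2\Delta])+\Delta^{-2}$, and let $v\in v(\theta)$. W.o.p., for every ray from $x$ with tilt $\theta'$ satisfying $|\theta'-\theta|\le\Delta/2$, and every site $u$ on it with $m=u_1-x_1\in[1,n]$,*
$$|u_2-x_2-vm|\le K^3W,\qquad T^\theta(x,u)\le K^3\big(|\theta'-\theta|W+\sqrt W\big).$$

*Proof.* Let $u^*$ be optimal for $S_m^\theta(x)$, and put $\zeta=|u-u^*|$. We have $T(x,u)=\beta(x)-\beta(u)\le T(x,u^*)+\beta(u^*)-\beta(u)$. Proposition 11 therefore gives
$$T^\theta(x,u)\le S_m^\theta(x)+|\theta'-\theta|\,\zeta+K(1+\zeta)^{1/2}.$$
On the other hand, (2) and Proposition 6, applied to the tilts $\theta$ and $\theta\pm\Delta$, give $T^\theta(x,u)\ge\Delta\zeta-N^\varepsilon\Delta W$. Here we used $\sqrt W\le\Delta W$.

Together these inequalities imply $\zeta\le K^3W/2$. Both claims now follow from Proposition 6. ∎

## 5 A lower bound for increments

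We return to the setting of Section 3, this time with sparse marks. Sparse marks force nearby optimal paths to meet.

**Proposition 13.** *Let $K^{10}\le V\le n/K$. For large $N$ there is $r\le V$ such that*
$$\mathbb E|S(0)-S(r\mathbf e_2)|\ge K^{-3}\sqrt V.$$

The idea is to pull the two territories apart. This opens a gap of fresh edges, which offer shortcuts to the winner at its contacts.

Take $x=0$, $y=r\mathbf e_2$ with $K^2\le r\le V$, and $e=K\mathbf e_2$. W.o.p. there is a mark within distance $o(n)$ of any prescribed site of $H_n$. By (1) and (5), the optimal paths therefore have tilt $\theta+o(1)$. Since $r=o(n)$, so does the vector from either source to either optimal mark.

Call a contact $(u,v)$ a **corner** if $v_1\le n-K$ and the edges $uv$ and $vv_+$ are perpendicular. Write $u'=u+v_+-v$ for the fourth site of the square that they span.

**Lemma 14.** *The following hold w.o.p., for all $s$.*

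*(a) If type 1 wins, no site within distance 2 of $\gamma_x-e$ has type 2. If type 2 wins, no site within distance 2 of $\gamma_y+e$ has type 1.*

*(b) For every corner, either $u'$ has the losing type or $\tau(u')>\tau(v_+)$.*

*Proof.* By symmetry, assume that type 1 wins. Let $z$ be the last site of $\gamma_x$.

(a) Suppose that $v\in\gamma_x$, and that $q$ has type 2 with $|q-(v-e)|\le2$. Follow the geodesic from $y$ to $q$, go to $v$ by a shortest lattice path, and continue along $\gamma_x$. By this route, type 2 would reach $z$ at most $CK\log^2N$ later than $\tau(z)$. So the route is $CK\log^2N$-optimal, and Lemma 8 applies to it.

One of $|v-x|$ and $|q-y|$ is at least $K^2/3$, so directedness gives $v_1\ge cK^2$. Hence the geodesics from $x$ to $v$ and from $y$ to $q$ both have good tilts. By Lemma 9 they meet. This is impossible, because they consist of sites of different types.

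(b) Let $\Gamma$ be the path that follows the geodesic from $y$ to $u$, steps to $v$, and continues along $\gamma_x$. It is self-avoiding and $\log^2N$-optimal. As in (a), we have $v_1\ge cK^2$.

Keep the part of $\Gamma$ from its last leftmost site to the next rightmost site, and extend it by horizontal half-lines. This gives a simple curve that divides the plane into two sides. By directedness, only sites within $o(K)$ of $y$ or $z$ have been discarded, so the curve contains $u$, $v$ and $v_+$. It turns at $v$. The other two edges at $v$ lie on one side, which we call outer, and the square $uvv_+u'$ lies on the inner side.

Let $\pi$ be a geodesic from $x$ to a site within distance 2 of $v$, consisting of type 1 sites infected before $v_+$. By directedness, and since $v_1\le n-K$, it avoids both half-lines. It can meet $\Gamma$ only at $v$, since the earlier sites of $\Gamma$ have type 2 and the later ones are infected too late. If it passes through $v$, it uses the two outer edges. So $\pi$ never changes sides.

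Taking for $\pi$ the part of $\gamma_x$ up to $v$ shows that $x$ is on the outer side. Therefore no such $\pi$ ends at $u'$. ∎

*Proof of Proposition 13.* Write $D_r=D_{0,r\mathbf e_2}$ and $A=\max_{r\le V}\mathbb E|D_r|$. Let $\phi$ be the even convex function with $\phi(0)=0$ and $\phi''=\mathbf 1_{[-4A,4A]}$. Put $\Phi(r)=\mathbb E\phi(D_r)$, so that $0\le\Phi(r)\le4A^2$ for $r\le V$.

Let $\mathcal M$ be the event that $|D_r|\le4A$ and that there is a junction $v$ with $v_1\le n-K$.

**Step 1: shortcuts.** By Lemma 14(a), w.o.p. the winning path and its final mark are copied exactly into $\hat\omega$.

Consider a corner and the three oriented steps $v\to u\to u'\to v_+$, shifted by $e$ if type 2 wins. The winner has not read the first step, because $u$ is infected before $v$. It has not read the second, because $u$ has the losing type. It has not read the third, by Lemma 14(b). The loser has read none of them, by Lemma 14(a).

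These steps therefore carry fresh weights. Using them in place of $vv_+$, when they are lighter, saves at least $c\min\{\omega_{vv_+},1\}^4$ in conditional expectation. Savings on different edges of the winning path add up, and each edge belongs to at most two corners.

By directedness, w.o.p. a junction is neither $x$ nor $y$. It then has two entrances, and at least one is perpendicular to $vv_+$. So (3) and Lemma 4 give
$$\Phi(r+K)-\Phi(r)\ge c\,\mathbb E\big[\mathbf 1_{\mathcal M}\min\{\omega_{vv_+},1\}^4\big]-N^{-1}.\tag{6}$$

**Step 2: the edge after the junction.** Put $m=\lceil\log^2N\rceil$ and $t=1/(10m)$. On $\mathcal M$, w.o.p., one of the first $m$ edges after the junction has weight at least $1/10$. Let $f$ be the first such edge, and say that it is the $k$th.

If $k\ge2$, let $\Sigma$ consist of the $k-1$ sites of the common path from $v_+$ to the start of $f$. Subtract $t$ from $\omega_f$, and add $t$ to every other edge with exactly one endpoint in $\Sigma$. A self-avoiding path from $x$ or $y$ to $H_n$ that uses $f$ must use another such edge, so it does not become lighter. The weights of $\gamma_x$ and $\gamma_y$ are unchanged. Thus these paths, their junction and $D_r$ are unchanged, and now $\omega_{vv_+}\ge t$.

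For fixed $k$ this map is injective, is piecewise a translation, and raises the total weight by at most $4mt<1$. Summing over $k$ gives
$$\mathbb P(\mathcal M,\ \omega_{vv_+}\ge t)\ge c\,\mathbb P(\mathcal M)/m-N^{-1}.\tag{7}$$

**Step 3: junctions are likely.** Let $b_i$ be the first site on $H_{n-K}$ of the optimal path from $ir\mathbf e_2$, for $0\le i\le n$. We claim that w.o.p. $b_i=b_j$ implies $b_l=b_i$ whenever $i<l<j$.

Indeed, take the paths from sources $i$ and $j$ up to their junction, together with the leftward half-lines from these sources. This curve separates source $l$ from the rest of $H_{n-K}$. By directedness, the path from source $l$ avoids the half-lines. So it meets one of the two paths, and coincides with it from then on.

W.o.p. the sites $b_i$ lie in a fixed interval of length $Cnr$, each within distance $CK$ of a mark. The expected number of indices with $b_i\ne b_{i+1}$ is therefore at most $CKnr/V$. By stationarity, $\mathbb P(b_0\ne b_1)=o(1)$ for $r\le V/K^2$. Markov's inequality gives $\mathbb P(|D_r|>4A)\le1/4$, so $\mathbb P(\mathcal M)\ge1/2$.

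By (6) and (7), we now have $\Phi(r+K)-\Phi(r)\ge1/K$ for $K^2\le r\le V/K^2$. Summing along an arithmetic progression gives $4A^2\ge V/(2K^4)$. ∎

## 6 Rarity of disjoint geodesics

**Theorem 15.** *Let $\eta>0$ be small and let $\theta$ be a good tilt. W.o.p., every family of pairwise disjoint rays that start within distance $N$ of the origin, and have tilts within $N^{-1/2}$ of $\theta$, has at most $N^{9\eta}$ members.*

Heuristically, if there were many such rays, then many of them would share one thin corridor. A path confined to a prescribed thin corridor is typically too heavy to be a geodesic, so it is very unlikely that many disjoint paths in that corridor are all light.

The length of the corridor must be adapted to the unknown curvature of the shape near $\theta$. We begin with this choice.

### 6.1 Choice of scales

Take $\delta=\eta/100$. By Lemma 7 and the pigeonhole principle, there is $\Delta\in[N^{-1/2+\eta},N^{-1/2+2\eta}]$ such that $J=[\theta-\Delta,\theta+\Delta]$ satisfies
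$$\nu([\theta-4\Delta,\theta+4\Delta])\le C_\eta\,\nu(J).$$
Put
$$\sigma=1/\Delta,\qquad W=K\sigma^2,\qquad\ell=\lceil W/\nu(J)\rceil,\qquad M=K^4\sigma .$$
By Lemma 7, $\ell$ is bounded by a power of $N$. We use the notation of Lemma 10 with $n=\ell$, and write $X(j)=t^\theta(0,j)$. Proposition 6 gives $|S^\vartheta|\prec\sqrt W$ whenever $|\vartheta-\theta|\le2\Delta$.

Let $[d_-,d_+]$ be $\ell$ times the convex hull of $v(J)$. Its length is $W+O(1)$. W.o.p. the tilt $\theta+2\Delta$ dominates $d_+-W/10$. Indeed, a minimizer with smaller displacement would, by (2), give
$$S^{\theta+\Delta}\le S^{\theta+2\Delta}-\Delta W/10,$$
which is impossible because $\Delta W=\sqrt K\sqrt W$. The mirror statement holds for $\theta-2\Delta$ and $d_-+W/10$.

Write $F=F^{\theta+2\Delta}$. If $(\ell,j)$ has good tilt and $0\le u\le d_+-W/10-j$, then Lemma 10 gives
$$X(j+u)\le X(j)+2\Delta u+F(j+u)-F(j)+K^2 .\tag{8}$$

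Let $\mathcal J=[d_-+W/10,\,d_+-W/10]$. By Proposition 6, the minimizer of $X$ is within $KW$ of every point of $\mathcal J$. Start from the minimizer and apply (8) or its mirror version. This shows that, w.o.p.,
$$X(j)\ge-M\ \text{ for all }j,\qquad X(j)\le M\ \text{ for }j\in\mathcal J.\tag{9}$$

### 6.2 The cost of a prescribed step

**Lemma 16.** *If $(\ell,j)$ has good tilt, then $\mathbb E\min\{X(j),6M\}\ge K^{-8}\sigma$.*

*Proof.* We first show that
$$\mathbb ES^\theta_n\ge-K^2\qquad\text{for }n\ge K.\tag{10}$$
By directedness, w.o.p. $S_n^\theta(0)$ equals its version restricted to the slab $-K<z_1<n+K$. Follow the restricted optimal path, then $2K$ horizontal edges, then the next restricted optimal path, and so on.

Successive slabs are disjoint, and each horizontal link has expected reduced weight $O(K\log^2N)$. So the expected reduced weight per round is at most $\mathbb ES_n^\theta+K^2$. This cannot be negative, since $\mathbb ES^\theta_m/m\to0$. This proves (10).

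By symmetry, assume that $j$ is at most the midpoint of $\mathcal J$. Write $\tilde X=\min\{X(j),6M\}$ and $V=K^{-8}\sigma^2$. Mark the sites of $H_\ell$ independently with probability $1/V$, and let $g$ be the minimum of $X$ over the marks. W.o.p. there is a mark in $\mathcal J$, so $|g|\le M$ by (9).

Let $j+u$ be the first mark at or above $j$. Then w.o.p.
$$g\le\tilde X+2\Delta u+F(j+u)-F(j)+K^2.$$
If $X(j)\le6M$, this follows from (8). Otherwise it follows from $g\le M$ and $|F(j+u)-F(j)|\le M$. The variable $u$ is independent of the weights, and the increments of $F$ have mean zero. Hence
$$\mathbb Eg\le\mathbb E\tilde X+2\Delta V+2K^2.\tag{11}$$

Now let $g(i)$ be the translate of $g$ that starts at the site $(\ell+2K,i)$, all translates using one set of marks. By Proposition 13, there is $r\le V$ such that $\nabla g=g(j)-g(j+r)$ satisfies $\mathbb E|\nabla g|\ge K^{-7}\sigma$. Put $\nabla F=F(j+r)-F(j)$.

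For every $i$ we have $S^\theta_{2\ell+2K}(0)\le X(i)+g(i)+K^2$. It follows that, w.o.p.,
$$S^\theta_{2\ell+2K}(0)\le\tilde X+g(j)-(\nabla g-\nabla F-2\Delta r)_++2K^2 .$$
If $X(j)\le6M$, take the better of $i=j$ and $i=j+r$, and use (8). Otherwise the right side is at least $2M+K^2$, and any $i\in\mathcal J$ will do.

By directedness, $\nabla F$ and $\nabla g$ agree w.o.p. with versions determined on opposite sides of $H_{\ell+K}$. These versions are independent and have mean zero. Jensen's inequality therefore gives $\mathbb E(\nabla g-\nabla F)_+\ge\frac12\mathbb E|\nabla g|-1$. Taking expectations and using (10) and (11), we obtain
$$2\,\mathbb E\tilde X\ge\tfrac12K^{-7}\sigma-4\Delta V-CK^2 .$$
Since $\Delta V=K^{-8}\sigma$, the lemma follows. ∎

### 6.3 Proof of Theorem 15

Put
$$h=\lceil N^\eta\rceil,\qquad r=\lceil N^{-\eta}\sigma^2\rceil,\qquad \Lambda=K^{-8}\sigma.$$
By directedness, the rays in question first meet $H_{2N}$ within distance $CN$ of the origin. We discard their initial parts and translate, so that they start on $H_0$.

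Apply Lemma 12 with $n=h\ell$. The width appearing there is at most $C_\eta hW$, and $|\theta'-\theta|\le N^{-\eta}\Delta$. So, w.o.p., each of the rays has two properties:

1. For $0\le i\le h$, the height of its first site on $H_{i\ell}$ lies in a deterministic interval of length $CN$.
2. Its reduced weight up to $H_{h\ell}$ is at most $K^5N^{-\eta/2}h\sigma$, which is less than $h\Lambda/4$.

**Many rays share a corridor.** Suppose that there are more than $N^{9\eta}$ disjoint rays. Sort them into bins of length $r/2$ according to the sum of their $h+1$ heights. Since $r\ge N^{1-5\eta}$, there are at most $CN^{6\eta}$ bins. So some bin contains at least $m=\lceil N^{2\eta}\rceil$ rays.

By Lemma 9, one of two disjoint rays cannot be $K$ above the other at one value of $i$ and $K$ below it at another. The heights of two rays in the same bin therefore differ by at most $r/2+hK\le r$ for every $i$. Let $y_0,\dots,y_h$ be the heights of one of these rays. By Lemma 8, each vector $(\ell,y_{i+1}-y_i)$ has good tilt.

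For such a sequence, let $E$ be the following event: there is a path of reduced weight at most $h\Lambda/4$ that runs through the windows $\{i\ell\}\times[y_i-r,y_i+r]$ in order, from the first to the last. We have shown that, for one of at most $(CN)^{h+1}$ sequences, $E$ is realized by $m$ disjoint paths.

**A single corridor.** Fix a sequence. For each $i$, we compare the reduced time between a site of window $i$ and a site of window $i+1$ with the reduced time $X_i$ between two fixed endpoints of these windows.

If $y_{i+1}-y_i$ is at most the midpoint of $\mathcal J$, take the endpoints with the largest displacement. Otherwise take those with the smallest. Two applications of Lemma 10, or of its mirror version, show that w.o.p. every reduced time between the two windows is at least
$$X_i-8\Delta r-CK^2\sqrt r=X_i-o(\Lambda).$$
Up to a negligible event, $E$ therefore implies that $Y=\sum_{i<h}\min\{X_i,6M\}$ is at most $h\Lambda/2$.

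By Lemma 16 we have $\mathbb EY\ge h\Lambda$, while $Y\le6hM$. Hence $\mathbb P(Y>h\Lambda/2)\ge\Lambda/(12M)$, and $\mathbb P(E)\le1-K^{-13}$.

The van den Berg–Kesten inequality [BK85], in the form given in [K86, Section 4], bounds the probability that a decreasing event is realized by $m$ edge-disjoint paths by the $m$th power of its probability. The union bound over sequences is thus at most
$$(CN)^{h+1}\exp(-mK^{-13}),$$
which decays faster than every power of $N$. ∎

## 7 Survival from disks and cones

*Proof of Theorem 1.* Apply Proposition 11 with $N=R$, and put $w=KR^{2/3}$. For $\theta\in\Theta_1$, let $a(\theta)$ be the point where $\rho_\theta$ is maximal on the circle of radius $R$. The direction of $(\lambda(\theta),\theta)$ is a bi-Lipschitz function of $\theta$, because $\lambda-\theta\lambda'=\mu(1,v(\theta))$ is bounded above and below.

Suppose that $x$ minimizes a Busemann function with tilt $\theta$ among the sites of the disk. Compare $x$ with a site of the disk next to $a=a(\theta)$. Proposition 11 gives
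$$c|a-x|^2/R\le\rho_\theta(a-x)\le CK(1+|a-x|)^{1/2}.$$
Hence, w.o.p.,
$$|x-a(\theta)|\le w.\tag{12}$$

For the lower bound, fix $\theta\in\Theta_1$, and let $z_k\to\infty$ with $\theta(z_k)\to\theta$. Some site of the disk is closest to infinitely many $z_k$. This site survives, and it minimizes a Busemann function with tilt $\theta$. By (12), there is a survivor within distance $w$ of every $a(\theta)$. So $\mathcal N_R\ge cR/w$.

For the upper bound, choose for each survivor a ray consisting of sites of its type. These rays are disjoint. By lattice symmetry it suffices to count those with tilts in $\Theta_1$. Each survivor minimizes the Busemann function of its own ray, so (12) holds.

Divide $\Theta_1$ into $O(\sqrt w)$ intervals of length $w^{-1/2}$. The survivors whose tilts lie in one interval are contained in a fixed ball of radius $C(w+Rw^{-1/2})\le Cw$. Theorem 15, with $N=w$, shows that w.o.p. there are at most $Cw^{9\eta}$ of them. Thus $\mathcal N_R\le Cw^{1/2+9\eta}$. Since $\delta$ and $\eta$ are arbitrary, the theorem follows. ∎

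*Proof of Theorem 2.* Take $N=t$. For each edge $uu'$ counted by $Z_t$, choose a ray of $\mathcal T_0$ through it. The parts of these rays from $u'$ onward are disjoint, because $\mathcal T_0$ is a tree. Again it suffices to count the rays with tilts in $\Theta_1$.

Divide $\Theta_1$ into $O(t^{1/3})$ intervals of length $\Delta=t^{-1/3}$. For an interval with center $\theta$, apply Lemma 12 with $n=Ct$, and write $W_\theta$ for the width appearing there. The enlarged intervals have bounded overlap, so
$$\sum_\theta W_\theta\le Ct.$$

For a ray with tilt in this interval, $u'$ lies within $K^3W_\theta$ of a fixed line through the origin with slope in $v(\theta)$. Moreover, $T(0,u')=t+O(\log^2t)$ and $|T^\theta(0,u')|\le CK^3t^{2/3}$, by Lemma 12 and (1). Hence $|\rho_\theta(u')-t|\le CK^3t^{2/3}$.

This region is covered by $CK^6W_\theta t^{-2/3}$ balls of radius $t^{2/3}$. Theorem 15, with $N=t^{2/3}$, applies to each ball. Summing over $\theta$ gives $Z_t\le CK^6t^{1/3+6\eta}$ w.o.p. Since $Z_t$ is nondecreasing, the Borel–Cantelli lemma gives the first assertion.

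For the second, take $t=Cn$ so large that w.o.p. the box is infected by time $t$. Each site of $\mathcal T_0$ in the box then lies on one of $Z_t$ geodesics, and each of these has $O(t\log^2t)$ sites. ∎

*Proof of Theorem 3.* By lattice symmetry, assume that $|\xi_2|\le\xi_1$. Choose $\theta\in\Theta_1$ so that $\rho_\theta(y)$ is a positive multiple of $\xi\cdot y$. Put $N=(\pi/2-\alpha)^{-1}$ and $\mathcal C=\mathcal C^\xi_\alpha$. Then $\rho_\theta(y)\le-c|y|/N$ on $\mathcal C$.

Let $\beta$ be a Busemann function with tilt $\theta$. By Proposition 11 with small $\delta$, w.o.p. $\beta(y)>\beta(0)$ for all sites $y\in\mathcal C$ with $|y|\ge L:=N^{2+\varepsilon/2}$. So $\beta$ attains its minimum over $\mathcal C$ at a site $x$ with $|x|<L$.

The function $\beta$ decreases strictly along the associated ray from $x$. That ray therefore leaves $\mathcal C$ at once, and $x$ is a boundary site of the cone. For $u$ on the ray and $y\in\mathcal C\setminus\{x\}$,
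$$T(y,u)\ge\beta(y)-\beta(u)\ge\beta(x)-\beta(u)=T(x,u),$$
and almost surely $T(y,u)\ne T(x,u)$. Thus $x$ survives against the rest of $\mathcal C$. In particular it survives against the rest of $x+\mathcal C$, which is a subset of $\mathcal C$.

There are at most $CL$ boundary sites within distance $L$ of the tip. By translation invariance, each survives against its own cone with probability $\mathbb P(G_{\xi,\alpha})$. Hence $CL\,\mathbb P(G_{\xi,\alpha})\ge1/2$ for large $N$. ∎
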